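\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{op}[thm]{Open Problem}
\newtheorem{defn}[thm]{Definition}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\dv{\operatorname{div}}
\def\sing{\omega^{\rm sing}}
\def\un{\omega^{\rm un}}

\begin{document}

\title[Rigidity of distinguished sign vortex sheets]{Rigidity of distinguished sign vortex sheets for the $2$D Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Delort's theorem produces weak solutions of the $2$D Euler equations from vortex sheets of distinguished sign, but it does not say whether they transport their vorticity. For mixed sign, transport can fail even with vorticity in $L^p$, $p>1$. We prove that a one-sided bound prevents this. If the negative part of the vorticity is square integrable, then the absolutely continuous part of the vorticity, and every bounded passive scalar, obey the chain rule up to an error bounded by the purely unrectifiable part of the vorticity. Thus \emph{every} weak solution with nonnegative integrable vorticity is renormalized and Lagrangian. In the presence of rectifiable vortex sheets there is still a unique Lagrangian flow, and the sheets exchange no circulation with the surrounding fluid. For an arbitrary Delort solution, transport can fail only on an area of the order of the circulation times the elapsed time.

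The proof shows that the level sets of a maximal function of the vorticity are almost material.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be open. We study the incompressible Euler equations
\begin{equation}\label{Euler}
\partial_tu+u\cdot\nabla u=-\nabla P,\qquad \dv u=0\qquad\text{in }\Omega\times(0,T),
\end{equation}
in the \emph{vortex sheet} class of DiPerna and Majda \cite{DM}:
\begin{equation}\label{Class}
u\in L^\infty(0,T;L^2_{loc}),\qquad \omega:=\operatorname{curl}u\in L^\infty(0,T;\mathcal M_{loc}).
\end{equation}
Here $\mathcal M$ denotes signed Radon measures. A \emph{weak solution} is a divergence-free field as in \eqref{Class} that satisfies \eqref{Euler} against divergence-free test fields. Its vorticity has a weak-$*$ continuous representative, so $\omega(t)$ is a measure for every $t\in[0,T]$. No boundary condition is imposed.

The sign of the vorticity has shaped the theory of this class. For distinguished sign, Delort \cite{Delort} proved global existence, and Majda \cite{Majda} obtained solutions by vanishing viscosity. For mixed sign, Dom\'inguez and Spector \cite{DS} determined the logarithmic decay of the vorticity maximal function that excludes energy concentration, and Li \cite{Li} recently obtained global existence by convex integration.

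Once solutions exist, one wants to know whether they behave like fluid flows. The basic law of planar flow is that vorticity is carried by the particles. Its Eulerian form is \emph{renormalization}:
\begin{equation}\label{Ren}
\partial_t\beta(\omega)+\dv(u\,\beta(\omega))=0\qquad\text{for all bounded }\beta\in C^1(\R).
\end{equation}
The classical result is due to DiPerna and Lions \cite{DL}; see also \cite{LMN}.

\begin{thm}\label{ThmDL}
A weak solution with $\omega\in L^\infty(0,T;L^2_{loc})$ satisfies \eqref{Ren}.
\end{thm}

Bru\`e, Colombo and Kumar \cite{BCK} showed that this is false if $L^2$ is replaced by $L^p$ with $p>1$ close to $1$, and asked which weak solutions are renormalized. Their examples have mixed sign, as do the non-renormalized solutions in \cite{Li}. In Delort's class the question takes the following form.

\begin{op}\label{OP}
Is every weak solution with integrable vorticity of distinguished sign renormalized? If the vorticity is a measure, can a vortex sheet dissolve into the surrounding fluid, or absorb vorticity from it?
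\end{op}

\subsection{The main results}\hfill

We answer the first question affirmatively, and the second negatively for as long as the sheet is rectifiable. Instead of a sign we assume only
\begin{equation}\label{H}
\omega^-\in L^2_{loc}(\Omega\times[0,T]).
\end{equation}
For every $t$, write the Lebesgue decomposition as $\omega(t)=f(t)\,dx+\sing(t)$. By \eqref{H}, $\sing(t)\ge0$ for a.e.\ $t$.

\begin{defn}\normalfont
A point $y$ is a \emph{sheet point} of $\omega(t)$ if, as $r\to0$, the measures $E\mapsto r^{-1}\omega^+(t)(y+rE)$ converge weakly-$*$ to $\kappa\mathcal H^1|_L$, for some $\kappa\in(0,\infty)$ and some line $L$ through the origin. We denote by $\un(t)$ the restriction of $\sing(t)$ to the set of points that are not sheet points.
\end{defn}

By \cite[Theorem 2.83]{AFP} and Besicovitch differentiation, $\un(t)$ is the purely unrectifiable part of $\sing(t)$.\footnote{The set of $(y,t)$ such that $y$ is a sheet point of $\omega(t)$ is Borel, since it is described by a limit of Borel functions that are continuous in $r$. We also write $\un$ and $|\omega|$ for the space-time measures $\un(t)\,dt$ and $|\omega(t)|\,dt$.} It vanishes exactly when $\sing(t)$ is given by a density with respect to arc length on countably many Lipschitz curves. In that case we call $\sing(t)$ \emph{rectifiable}; this includes $\sing(t)=0$. Cantor measures of the kind used in \cite{DS} are purely unrectifiable.

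Our first theorem is local.

\begin{thm}[Chain rule]\label{ThmMain}
Let $u$ be a weak solution satisfying \eqref{H}. Let $\theta$ be either the density $f$, or a bounded, weak-$*$ continuous solution of $\partial_t\theta+\dv(u\theta)=0$. Then, for every bounded Borel function $\beta$, every $\psi\in C_c^\infty(\Omega\times[0,T])$ and all $0\le s<t\le T$,
\begin{multline}\label{Chain}
\bigg|\int\beta(\theta(t))\psi(t)\,dx-\int\beta(\theta(s))\psi(s)\,dx-\int_s^t\!\!\int\beta(\theta)(\partial_t\psi+u\cdot\nabla\psi)\,dx\,d\tau\bigg|\\
\le C_*\sup|\beta|\int_s^t\!\!\int|\psi|\,d\un(\tau)\,d\tau ,
\end{multline}
where $C_*$ is an absolute constant.
\end{thm}

In particular \eqref{Ren} holds whenever $\omega^+\in L^1$ and $\omega^-\in L^2$, so that the hypothesis of Theorem \ref{ThmDL} is needed on one side only. By \cite{BCK}, it cannot be removed on both sides.

In the next two statements $\Omega=\R^2$, $\omega\in L^\infty(0,T;\mathcal M(\R^2))$ has finite mass, and $u=K*\omega$ with $K(z)=z^\perp/(2\pi|z|^2)$. A \emph{regular Lagrangian flow} is a map $X$ such that $X(\cdot,x)$ is an integral curve of $u$ starting at $x$ for a.e.\ $x$, and $X(t,\cdot)_\#dx\le C\,dx$.

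\begin{thm}[Lagrangian structure]\label{ThmLag}
Let $u$ be a weak solution satisfying \eqref{H}, and suppose that $\sing(t)$ is rectifiable for a.e.\ $t$. Then:
\begin{itemize}
\item $u$ has a unique regular Lagrangian flow $X$, and $X(t,\cdot)$ preserves area;
\item $f\in C([0,T];L^1)$, and $f(X(t,x),t)=f(x,0)$ for every $t$ and a.e.\ $x$;
\item the circulation $\sing(t)(\R^2)$ does not depend on $t$;
\item if $\omega(t)\in L^1$ for a.e.\ $t$, then $\omega(t)\in L^1$ for every $t$, including $t=0$.
\end{itemize}
\end{thm}

By the last item, no solution of distinguished sign can turn a vortex sheet into an integrable vorticity instantaneously. The third theorem makes no structural assumption, and so applies to every solution with nonnegative vorticity furnished by \cite{Delort,Majda}.

\begin{thm}[Arbitrary Delort solutions]\label{ThmDelort}
Let $u$ be a weak solution with $\omega\ge0$. Set $\Gamma=\omega(0)(\R^2)$ and
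\begin{equation}\label{Area}
A(t)=C_*\int_0^t\un(\tau)(\R^2)\,d\tau .
\end{equation}
Then $A(t)\le C_*\Gamma t$, and:
\begin{itemize}
\item the areas of $\{f(t)>\lambda\}$ and $\{f(0)>\lambda\}$ differ by at most $A(t)$, for every $\lambda>0$. If $\omega(0)$ is purely singular, then $|\{f(t)>0\}|\le A(t)$;
\item two solutions of $\partial_t\theta+\dv(u\theta)=0$ in $L^\infty(0,T;L^1\cap L^\infty)$ with the same datum agree at time $t$ outside a set of area $A(t)$;
\item if $\omega(0)\in L^1$ and $F(a)=\sup_{|E|\le a}\int_E\omega(0)$, then $\sing(t)(\R^2)\le F(A(t))$. If moreover $\int_0^1da/F(a)=\infty$, then $\sing\equiv0$ and Theorem \ref{ThmLag} applies.
\end{itemize}
\end{thm}

The last condition holds, for instance, if $e^{c\,\omega(0)}-1\in L^1$ for some $c>0$.

Two questions remain open. We do not know whether the right-hand side of \eqref{Chain} can be replaced by zero, nor the smallest exponent that can replace $2$ in \eqref{H}.

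\subsection{Earlier contributions on the renormalization problem}\hfill

\subsubsection{\textbf{Solutions obtained by approximation}}
Vanishing viscosity limits are renormalized for $L^p$ data, $p>1$, by Crippa and Spirito \cite{CS}, and for $L^1$ data by Crippa, Nobili, Seis and Spirito \cite{CNSS}. Lagrangian solutions with $L^1$ vorticity were constructed in \cite{BBC}. These arguments use the approximating sequence, and say nothing about other weak solutions with the same datum.

\subsubsection{\textbf{Linear transport theory}}
The closest result for arbitrary solutions is the uniqueness theorem of Bru\`e, Colombo and De Lellis \cite{BCD} for nonnegative solutions of the continuity equation. For a planar field in $W^{1,p}$ and a density in $L^p$ it applies when $p>3/2$. This range cannot be improved within the linear theory \cite{BCK2}. Theorem \ref{ThmMain} reaches $p=1$, and measures, by using that the density is the curl of the field.

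Flows are well defined for $BV$ fields by Ambrosio \cite{A}, and for fields with integrable vorticity by Bouchut and Crippa \cite{BC}. The velocity of a general rectifiable sheet belongs to neither class. De Lellis \cite{DeL} asked whether fields with measure vorticity have the renormalization property. Theorem \ref{ThmMain} gives a positive answer for Euler flows with \eqref{H} and rectifiable singular part. Chain rules with a defect on the singular part of the derivative appear, for $BV$ fields, in \cite{A,ADM}.

\subsubsection{\textbf{Non-uniqueness}}
Being Lagrangian does not make a solution unique when the vorticity is unbounded; see the recent examples in \cite{Choi,HQSZ}. We make no uniqueness claim for \eqref{Euler}.

\subsection{Details about the proofs}\hfill

\subsubsection{\textbf{Some challenges in the proof}}
For $p<4/3$ the product $u\omega$ need not be integrable, so $\omega$ does not solve a continuity equation in the usual sense. One has only the symmetrized formulation of Delort and Schochet \cite{Delort,Sch}. In that formulation the commutator for the mollified vorticity tends to zero almost everywhere, for either sign. But it is quadratic in the vorticity, and below $L^2$ it has no integrable majorant. The examples of \cite{BCK} show that this obstruction is real.

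\subsubsection{\textbf{Strategy of the proof}}
We cut off the region where the maximal function $W=\sup_r\omega*\varphi_r$ exceeds a level $\lambda$. Outside that region the commutator is dominated, so everything depends on how much fluid crosses the level $W\approx\lambda$.

The averages $\omega*\varphi_r$ are signed, and therefore their evolution is known from the equation. By \eqref{H} they also control the averages of $|\omega|$. This is where the sign enters, and it yields a closed inequality of Riccati type, roughly
$$|(\partial_t+u\cdot\nabla)W|\lesssim W\,(W+S),$$
where $S$ is a maximal strain. A stopping time argument shows that $S$ has quadratic mean $O(\lambda)$ on $\{W\approx\lambda\}$, a set of area $O(1/\lambda)$. The flux through the level is thus bounded uniformly in $\lambda$. As $\lambda\to\infty$, integrable vorticity contributes nothing to this flux. Neither does a rectifiable sheet, whose blow-up is a steady shear flow.

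Truncation along level sets of a maximal function goes back to Acerbi and Fusco \cite{AF}. Maximal functions were brought into the theory of flows by Crippa and De Lellis \cite{CD}, and the smooth maximal strain is taken from \cite{BC}. Lemma \ref{LemCZ} is a variant of the Calder\'on--Zygmund decomposition combined with the Marcinkiewicz integral \cite{Stein}.

\subsection{Interpretation in terms of energy conservation}\hfill

There are solutions on $\T^2$ that start from rest, have vorticity in $L^\infty_tL^p_x$ for some $p>1$, and create energy \cite{BCK}. Under \eqref{H}, integrability of the initial vorticity propagates and excludes such behaviour.

\begin{cor}\label{CorEnergy}
Let $u$ be a weak solution on $\T^2$ satisfying \eqref{H}, with $\sing(t)$ rectifiable for a.e.\ $t$. If $\omega(0)\in L^{3/2}$, then $\|u(t)\|_{L^2}$ is constant.
\end{cor}

\subsection{Organization of the paper}\hfill

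Section \ref{S2} proves Theorem \ref{ThmMain}. The remaining statements are deduced from it in Section \ref{S3}.

\section{Proof of Theorem \ref{ThmMain}}\label{S2}

We write $\lesssim$ for inequalities up to an absolute constant, and $M$ for the centered Hardy--Littlewood maximal operator. Fix a radial $\varphi\in C_c^\infty(B(0,1))$ with $\varphi\ge0$, $\int\varphi=1$ and $\varphi>0$ on $\overline{B(0,1/2)}$. Set $\varphi_r=r^{-2}\varphi(\cdot/r)$ and $\bar g_r=g*\varphi_r$. Since $\varphi$ is radial,
\begin{equation}\label{Kernel}
K*\varphi_r=K\ \text{ outside }B(0,r),\qquad |\nabla^j(K*\varphi_r)(z)|\lesssim(r+|z|)^{-1-j},\quad j\le2.
\end{equation}
Put $k_r=\nabla(K*\varphi_r)$.

\subsection{Localization}\label{Loc}
Fix open squares $U\Subset U'\Subset\Omega$. Let $r_0$ be a power of $2$ with $4r_0<\operatorname{dist}(U,\partial U')$, and let $r_n=2^{-n}r_0$. For $r\le r_0$, the equation shows that $\bar\omega_r$ is Lipschitz on $U\times[0,T]$. The same holds for $\bar\theta_r$ if $\theta$ is a bounded passive scalar.

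Until Subsection \ref{Limit} we work at a fixed time outside a null set, and omit it from the notation. Let
$$\mu=\omega|_{U'}=\nu-p,\qquad \nu=\mu^+,\quad p=\mu^-\in L^2(\R^2),$$
and let $\|\mu\|$ be the total variation of $\mu$. The field $h=u-K*\mu$ has zero divergence and curl in $U'$, so it is harmonic there. By \eqref{Class}, there is $\Lambda>0$, independent of time, such that
\begin{equation}\label{Lambda}
\|\mu\|\le\Lambda r_0^2,\qquad |\nabla h(x)|\le\Lambda\quad\text{if }\operatorname{dist}(x,U)<2r_0 .
\end{equation}
For $\rho\ge0$ define, with $s>0$ in both suprema,
$$m_\rho(x)=\Lambda+\sup_{s\ge\rho}\frac{|\mu|(B(x,s))}{s^2},\qquad S_\rho(x)=\sup_{s\ge\rho}|k_s*\mu(x)|.$$

For $\zeta\in C_c^\infty(U')$ let $H_\zeta(y,z)=\frac12K(y-z)\cdot(\nabla\zeta(y)-\nabla\zeta(z))$, so that $|H_\zeta|\lesssim\|\nabla^2\zeta\|_\infty$. We use the identity of Delort and Schochet,
\begin{equation}\label{Sym}
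\frac d{dt}\int\zeta\,d\omega=\iint H_\zeta\,d\mu\,d\mu+\int h\cdot\nabla\zeta\,d\mu .
\end{equation}
To see it, note that by \eqref{Euler} the left side is a quadratic form in $u$, continuous on $L^2_{loc}$, which equals $\int\omega\,u\cdot\nabla\zeta$ for smooth fields. Since $K$ is odd, this form equals the right side of \eqref{Sym} when $u$ and $\mu$ are mollified. One may remove the mollification because $H_\zeta$ is bounded and continuous off the diagonal, while $\mu\in H^{-1}_{loc}(U')$ has no atoms.

\subsection{Transport of local averages}
For $x\in U$, $0<r\le r_0$ and $0\le\rho\le r$, set
$$D_{r,\rho}=\partial_t\bar\omega_r+\bar u_\rho\cdot\nabla\bar\omega_r,\qquad \bar u_0:=u.$$
Statements with $\rho=0$ are meant for a.e.\ $x$.

Let $\zeta=\varphi_r(\cdot-x)$. Split $\mu=\mu'+\mu''$, where $\mu'$ is the restriction of $\mu$ to a disc containing $B(x,2r)$. The field $w=K*\mu''+h$ is harmonic and divergence-free in $B(x,2r)$, so $\bar w_\rho(x)=w(x)$. As $\nabla\bar\omega_r(x)=-\int\nabla\zeta\,d\mu'$, identity \eqref{Sym} gives, for $\rho>0$,
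\begin{equation}\label{Split}
\begin{gathered}
D_{r,\rho}(x)=\iint q\,d\mu'\,d\mu'+\int(w-w(x))\cdot\nabla\zeta\,d\mu',\\
q(y,z)=H_\zeta(y,z)-\nabla\zeta(y)\cdot(K*\varphi_\rho)(x-z).
\end{gathered}
\end{equation}

\begin{lem}\label{LemComm}
For $c\in\R$ let $a_r(x,c)=r^{-2}|\mu-c\,dy|(B(x,2r))$. If $0\le\rho\le\rho'\le r\le r_0$, then on $U$
\begin{gather}
|D_{r,\rho}|\lesssim a_r(\cdot,c)\,(m_\rho+S_\rho+|c|),\label{Comm}\\
|D_{r,\rho}-D_{r,\rho'}|\lesssim\frac{\rho'}r\,m_\rho^2 .\label{Change}
\end{gather}
If $\theta$ is a bounded solution of $\partial_t\theta+\dv(u\theta)=0$, then for a.e.\ $x\in U$
\begin{equation}\label{Passive}
|\partial_t\bar\theta_r+u\cdot\nabla\bar\theta_r|(x)\lesssim(m_0+S_0)(x)\bigg(\fint_{B(x,r)}|\theta-c|^3\bigg)^{1/3}.
\end{equation}
\end{lem}

\begin{proof}
Take $\mu'=\mu|_{B(x,2r)}$. By \eqref{Kernel},
$$\nabla K*\mu''(x)=k_r*\mu(x)-k_r*\mu'(x),$$
which is bounded by a multiple of $(S_r+m_r)(x)$. The oscillation of $\nabla K*\mu''$ on $B(x,r)$ is at most a multiple of $r\int|z-x|^{-3}d|\mu''|\lesssim m_r(x)$. Together with \eqref{Lambda}, this gives
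\begin{equation}\label{Far}
\sup_{B(x,r)}|\nabla w|\lesssim(m_r+S_r)(x).
\end{equation}

Suppose first that $\rho=r$, so that $|q|\lesssim r^{-4}$. Both terms in \eqref{Split} vanish if $\mu'$ is replaced by $c\,dy|_{B(x,2r)}$. Indeed, a uniform disc induces a velocity orthogonal to $\nabla\zeta$, and we have $\int\nabla\zeta=0$ and $\dv w=0$. Subtracting these vanishing terms and using \eqref{Far} proves \eqref{Comm} for $\rho=r$.

Next, $|\nabla\bar\omega_r(x)|\lesssim a_r(x,c)/r$ for every $c$. By \eqref{Kernel} and a dyadic decomposition,
$$|\bar u_\rho(x)-\bar u_{\rho'}(x)|\lesssim\int_{B(x,\rho')}\frac{d|\mu|(z)}{\rho+|z-x|}\lesssim\rho'\,m_\rho(x).$$
Taking $\rho'=r$ gives \eqref{Comm} in general. Taking $c=0$ gives \eqref{Change}, since $a_r(x,0)\lesssim m_\rho(x)$.

Finally, $|K*\mu'(x)|$ and the $L^{3/2}$ average of $K*\mu'$ on $B(x,r)$ are both $\lesssim r\,m_0(x)$. With \eqref{Far} we obtain
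$$\Big(\fint_{B(x,r)}|u-u(x)|^{3/2}\Big)^{2/3}\lesssim r\,(m_0+S_0)(x).$$
Since $\dv u=0$,
$$(\partial_t\bar\theta_r+u\cdot\nabla\bar\theta_r)(x)=\int(u(x)-u(y))\cdot\nabla\varphi_r(x-y)\,(\theta(y)-c)\,dy,$$
and \eqref{Passive} follows from H\"older's inequality.
\end{proof}

\subsection{The strain is square integrable where the vorticity is not concentrated}

\begin{lem}\label{LemCZ}
Let $\rho$ be a power of $2$ and let $\lambda>0$. Let $G$ be a measurable set such that
\begin{equation}\label{Good}
\nu(B(x,s))\lesssim\lambda s^2+\int_{B(x,4s)}p\qquad\text{for all }x\in G,\ s\ge\rho .
\end{equation}
Then $\int_GS_\rho^2\lesssim\lambda\|\mu\|+\|p\|_2^2$.
\end{lem}

\begin{proof}
For $g\in L^2$ we have $\sup_s|k_s*g|\lesssim M(\nabla K*g)$, and therefore
\begin{equation}\label{L2}
\big\|\sup_s|k_s*g|\big\|_2\lesssim\|g\|_2 .
\end{equation}
This handles $p$, and it remains to consider $\nu$.

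Call a half-open dyadic square $Q$ of side $\ell_Q\ge\rho$ \emph{heavy} if
$$\nu(Q)>C_1|Q|\inf_Q(\lambda+Mp).$$
If $x\in G\cap3Q$, then $Q\subset B(x,3\ell_Q)$, and $B(x,12\ell_Q)\subset B(y,15\ell_Q)$ for all $y\in Q$. By \eqref{Good} we can thus fix an absolute $C_1$ such that $G\cap3Q=\emptyset$ for every heavy $Q$.

Very large squares are not heavy. Hence the maximal heavy squares, together with the squares of side $\rho$ not contained in a heavy one, form a partition $\mathcal Q$ of $\R^2$. Put
$$\alpha_Q=\frac{\nu(Q)}{|Q|},\qquad g=\sum_{Q\in\mathcal Q}\alpha_Q\mathbf 1_Q.$$
Each $Q\in\mathcal Q$ is either not heavy or has a parent that is not heavy, so $g\le4C_1(\lambda+Mp)$. The function $g$ is bounded and $\int g\le\|\mu\|$. Thus $\|g\|_2^2\lesssim\lambda\|\mu\|+\|g\|_2\|p\|_2$, which gives
\begin{equation}\label{g}
\|g\|_2^2\lesssim\lambda\|\mu\|+\|p\|_2^2 .
\end{equation}

Let $x\in G$, $s\ge\rho$ and $Q\in\mathcal Q$, with center $c_Q$. Either $x\notin3Q$, or $\ell_Q=\rho\le s$. In both cases \eqref{Kernel} gives
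$$|k_s(x-y)-k_s(x-c_Q)|\lesssim\frac{\ell_Q}{(\ell_Q+|x-c_Q|)^3},\qquad y\in Q.$$
Since $\nu-g\,dy$ has zero mean on each $Q\in\mathcal Q$,
$$\sup_{s\ge\rho}|k_s*(\nu-g)(x)|\lesssim I(x):=\sum_{Q\in\mathcal Q}\frac{\alpha_Q\ell_Q^3}{(\ell_Q+|x-c_Q|)^3}.$$
For $0\le\xi\in L^2$ we have
$$\int I\xi\lesssim\sum_Q\alpha_Q|Q|\inf_QM\xi\le\int g\,M\xi\lesssim\|g\|_2\|\xi\|_2.$$
So $\|I\|_2\lesssim\|g\|_2$, and \eqref{L2} and \eqref{g} finish the proof.
\end{proof}

\subsection{Averages are almost transported near sheet points}
For $y\in U'$ and $0<\delta<1$, let
$$e_\delta(y,r)=\sup\{r^2|D_{r,\rho}(x)|:\ x\in U\cap B(y,r),\ \delta r\le\rho\le r\},$$
with $\sup\emptyset=0$. This is a lower semicontinuous function of $y$.

\begin{lem}\label{LemFlat}
If $y\in U'$ is a sheet point, then $e_\delta(y,r)\to0$ as $r\to0$.
\end{lem}

\begin{proof}
Translate so that $y=0$, and set $\mu_r(E)=r^{-1}\mu(rE)$. Since $p\in L^2$, we have $\int_{B(0,s)}p=o(s)$. Hence $\mu_r$ and $|\mu_r|$ both converge to $\mu_0=\kappa\mathcal H^1|_L$. Also $|\mu|(B(0,s))\le C_ys$ for all $s>0$, for some finite $C_y$.

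Fix $R\ge4$ and use \eqref{Split} with $\mu'=\mu|_{B(0,Rr)}$. On $B(x,r)$ we have $|\nabla w|\lesssim C_y/(Rr)+\Lambda$. The second term of \eqref{Split}, multiplied by $r^2$, is therefore $\lesssim C_y(C_y/R+\Lambda r)$.

After rescaling, the first term multiplied by $r^2$ is the integral of $q$ against $\mu_r\otimes\mu_r$ over $B(0,R)^2$. Here $q$ is formed with scale $1$, a center $x\in B(0,1)$ and a parameter $\rho\in[\delta,1]$. These kernels are uniformly bounded, and equicontinuous away from the diagonal. The measure $\mu_0$ has no atoms and does not charge $\partial B(0,R)$. So the integrals converge, uniformly in $x$ and $\rho$, to $\iint q\,d\mu_0'\,d\mu_0'$, where $\mu_0'=\mu_0|_{B(0,R)}$.

This limit is $O(\kappa^2/R)$. Indeed,
$$\iint H_\zeta\,d\mu_0'\,d\mu_0'=\int\nabla\zeta\cdot(\mathrm{p.v.}\,K*\mu_0')\,d\mu_0',$$
and by oddness the principal value is $O(\kappa/R)$ on $L\cap B(0,2)$. In the remaining part of $q$, the vector $\int\nabla\zeta\,d\mu_0'$ is normal to $L$ and of size $O(\kappa)$. The normal component of $K*\varphi_\rho$ is odd in the variable along $L$, so the normal component of $K*\varphi_\rho*\mu_0'(x)$ is $O(\kappa/R)$.

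Let $r\to0$ and then $R\to\infty$.
\end{proof}

\subsection{The flux through a level set of the maximal function}
On $U$ define
$$W_n=\max_{0\le k\le n}\bar\omega_{r_k},\qquad W_\infty=\sup_nW_n .$$
Let $r(x)$ be the largest of $r_0,\dots,r_n$ at which the maximum defining $W_n(x)$ is attained. Set
$$E=E_{n,\lambda}=\{x\in U:\lambda\le W_n(x)\le2\lambda\},\qquad\Phi_{n,\lambda}=\frac1\lambda\int_E|D_{r(x),r_n}(x)|\,dx .$$

\begin{prop}\label{PropFlux}
For $\lambda\ge\Lambda$ and $n\ge0$,
\begin{gather}
m_{r_n}\lesssim\lambda+Mp\ \text{ on }\{W_n\le2\lambda\},\qquad\int_{\{W_n\le2\lambda\}}S_{r_n}^2\lesssim\lambda\|\mu\|+\|p\|_2^2,\label{OnGood}\\
\Phi_{n,\lambda}\lesssim\|\mu\|+\lambda^{-1}\|p\|_2^2 .\label{Flux1}
\end{gather}
Moreover,
\begin{equation}\label{Flux2}
\limsup_{\lambda\to\infty}\,\sup_n\Phi_{n,\lambda}\lesssim\big(\|\mu\|\,\un(U')\big)^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
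Let $W_n(x)\le2\lambda$. If $r_n\le s\le r_0/2$, choose $k\le n$ with $2s\le r_k<4s$. Then
$$s^{-2}\nu(B(x,s))\lesssim\nu*\varphi_{r_k}(x)=\bar\omega_{r_k}(x)+p*\varphi_{r_k}(x)\lesssim\lambda+s^{-2}\int_{B(x,4s)}p .$$
If $s>r_0/2$, the left side is at most $4\Lambda\le4\lambda$. Thus \eqref{Good} holds with $\rho=r_n$, and \eqref{OnGood} follows from Lemma \ref{LemCZ}.

Since $W_n\lesssim M\nu$, the weak type inequality gives $\lambda|E|\lesssim\|\mu\|$. Apply \eqref{Comm} with $c=0$, then Cauchy--Schwarz and \eqref{OnGood}. For every measurable $E'\subset E$ we get
\begin{equation}\label{Subset}
\frac1\lambda\int_{E'}|D_{r(x),r_n}|\lesssim\Big(\lambda|E'|+\frac{\|p\|_2^2}\lambda\Big)^{1/2}\Big(\|\mu\|+\frac{\|p\|_2^2}\lambda\Big)^{1/2}.
\end{equation}
The choice $E'=E$ proves \eqref{Flux1}.

To prove \eqref{Flux2}, fix $\delta\in(0,1)$. By Lemma \ref{LemFlat} and Egorov's theorem, there is a Borel set $\Sigma\subset U'$ of sheet points with these three properties:
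\begin{itemize}
\item $\sing(U'\setminus\Sigma)\le\un(U')+\delta$;
\item $e_\delta(y,r_k)\to0$ as $k\to\infty$, uniformly for $y\in\Sigma$;
\item for some $\kappa_0>0$, we have $\nu(B(y,r_k))\ge\kappa_0r_k$ for all $y\in\Sigma$ and all $k$ larger than a fixed integer.
\end{itemize}
Truncating the density of $\nu$ at a large height, write
$$\nu=\sing|_\Sigma+\nu_1+b\,dx,\qquad \nu_1\ge0,\quad\|\nu_1\|\le\un(U')+2\delta,\quad 0\le b\in L^\infty.$$
Let $E'$ be the set of $x\in E$ at which $Mp(x)>\lambda$ or $\sup_r\nu_1*\varphi_r(x)>\lambda/4$. Then
$$\lambda|E'|\lesssim\un(U')+2\delta+\lambda^{-1}\|p\|_2^2 .$$

Now let $\lambda\ge4\|b\|_\infty$, $x\in E\setminus E'$ and $r=r(x)$. By \eqref{OnGood}, $m_{r_n}(x)\lesssim\lambda$. From $\lambda\le\nu*\varphi_r(x)$ we deduce $(\sing|_\Sigma)*\varphi_r(x)\ge\lambda/2$. Consequently $B(x,r)$ contains a point $y\in\Sigma$, and $r^2\lesssim\|\mu\|/\lambda$. In particular $r\to0$ as $\lambda\to\infty$, uniformly in $x$ and $n$. For large $\lambda$,
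$$\kappa_0r\le\nu(B(x,2r))\lesssim\lambda r^2,\qquad\text{so that}\qquad r^{-1}\lesssim\lambda/\kappa_0 .$$
Put $\rho'=\max\{r_n,\delta r\}$. If $\rho'\ne r_n$ we use \eqref{Change}, and in either case
$$|D_{r,r_n}(x)|\lesssim|D_{r,\rho'}(x)|+\delta\lambda^2\lesssim\big(\kappa_0^{-2}e_\delta(y,r)+\delta\big)\lambda^2=(o(1)+\delta)\lambda^2,$$
uniformly in $x$ and $n$ as $\lambda\to\infty$. Integrate this over $E\setminus E'$, using $\lambda|E|\lesssim\|\mu\|$, and apply \eqref{Subset} on $E'$. We obtain
$$\limsup_{\lambda\to\infty}\,\sup_n\Phi_{n,\lambda}\lesssim\big(\un(U')+2\delta\big)^{1/2}\|\mu\|^{1/2}+\delta\|\mu\| .$$
Letting $\delta\to0$ proves \eqref{Flux2}.
\end{proof}

\subsection{Passage to the limit}\label{Limit}
We restore the time variable. When $\theta=f$, the symbol $\bar\theta_r$ will stand for $\bar\omega_r$. In both cases $\bar\theta_r(t)\to\theta(t)$ a.e.\ in $U$ as $r\to0$, for \emph{every} $t$. Write
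$$\mathcal C_r=\partial_t\bar\theta_r+u\cdot\nabla\bar\theta_r .$$

Fix $\lambda\ge\Lambda$ and let $G_\lambda=\{(x,t)\in U\times(0,T):W_\infty\le2\lambda\}$. By \eqref{OnGood}, monotone convergence and \eqref{H}, the function $m_0+S_0$ belongs to $L^2(G_\lambda)$. Apply \eqref{Comm} or \eqref{Passive} in two ways. With $c=0$, they show that $|\mathcal C_r|$ has an integrable majorant on $G_\lambda$, independent of $r$. With $c=\theta(x,t)$, they show that $\mathcal C_r\to0$ a.e.\ in $G_\lambda$, by the Lebesgue differentiation theorem for measures. Hence
\begin{equation}\label{Dom}
\lim_{r\to0}\iint_{G_\lambda}|\mathcal C_r|\,dx\,dt=0 .
\end{equation}

Let $\beta\in C^1(\R)$ with $|\beta|\le1$ and $\beta'$ bounded. Let $\psi\in C_c^\infty(U\times[0,T])$ with $|\psi|\le1$, and fix $s<t$. For a bounded function $g$ put
$$\mathcal L(g)=\int g(t)\psi(t)\,dx-\int g(s)\psi(s)\,dx-\int_s^t\!\!\int g\,(\partial_t\psi+u\cdot\nabla\psi)\,dx\,d\tau .$$
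Fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and set $\chi_n=\chi(W_n/\lambda)$ for $n\le\infty$.

For finite $n$, $W_n$ is a maximum of finitely many Lipschitz functions. Its derivatives therefore agree a.e.\ with those of the function attaining the maximum. Consequently, a.e.,
\begin{multline*}
(\partial_t+\bar u_{r_n}\cdot\nabla)\big(\chi_n\beta(\bar\theta_r)\big)\\
=\lambda^{-1}\chi'(W_n/\lambda)\,\beta(\bar\theta_r)\,D_{r(x,t),r_n}+\chi_n\,\beta'(\bar\theta_r)\,(\partial_t\bar\theta_r+\bar u_{r_n}\cdot\nabla\bar\theta_r).
\end{multline*}
Multiply by $\psi$, integrate by parts over $U\times(s,t)$, and let $n\to\infty$ with $r$ fixed. Since $\chi_n\to\chi_\infty$ pointwise and $\bar u_{r_n}\to u$ in $L^1$,
$$\big|\mathcal L(\chi_\infty\beta(\bar\theta_r))\big|\lesssim\int_s^t\sup_n\Phi_{n,\lambda}\,d\tau+\|\beta'\|_\infty\iint_{G_\lambda}|\mathcal C_r| .$$
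Let $r\to0$, using \eqref{Dom}, and then let $\lambda\to\infty$. At every time $W_\infty<\infty$ a.e., so $\chi_\infty\to1$ a.e. The bound \eqref{Flux1} supplies a majorant that is integrable in time, so Fatou's lemma applies to \eqref{Flux2}. With Cauchy--Schwarz in time we arrive at
\begin{equation}\label{Almost}
|\mathcal L(\beta(\theta))|\le C_*\Big(|\omega|\big(U'\times(s,t)\big)\ \un\big(U'\times(s,t)\big)\Big)^{1/2},
\end{equation}
where $C_*$ is absolute.

\subsection{The defect is carried by the unrectifiable part}
Inequality \eqref{Almost} shows that $t\mapsto\beta(\theta(t))$ is weak-$*$ continuous on $[0,T]$, and that
$$\sigma=\partial_t\beta(\theta)+\dv(u\beta(\theta))$$
is a Radon measure in $\Omega\times(0,T)$. Letting $U$ increase to $U'$, we find
\begin{equation}\label{Geo}
|\sigma|(V)\le C_*\big(|\omega|(V)\,\un(V)\big)^{1/2}
\end{equation}
for every open cube $V\Subset\Omega\times(0,T)$.

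Every open set is, up to a $|\sigma|$-null set, a countable disjoint union of such cubes: use a translate of the dyadic grid whose faces are not charged. By Cauchy--Schwarz, \eqref{Geo} holds for open sets. By outer regularity it holds for all relatively compact Borel sets.

There is a Borel set $Z$ with $\un=|\omega|\,|_Z$, namely the set of $(y,t)$ such that $y$ is not a sheet point and $r^{-2}|\omega(t)|(B(y,r))\to\infty$. Applying \eqref{Geo} to $V\cap Z$ and to $V\setminus Z$ gives $|\sigma|\le C_*\un$. Together with continuity in time, this is \eqref{Chain} for the functions $\beta$ considered so far.

Finally, the class of $\beta$ with $|\beta|\le1$ for which \eqref{Chain} holds, with $\sup|\beta|$ replaced by $1$, is closed under pointwise limits. So it contains all Borel functions with $|\beta|\le1$. \qed

\section{Proofs of Theorems \ref{ThmLag} and \ref{ThmDelort} and of Corollary \ref{CorEnergy}}\label{S3}

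\subsection{Two global identities}
Let $u=K*\omega$ be a weak solution in the plane satisfying \eqref{H}, and define $A(t)$ by \eqref{Area}. Since $K\in L^1+L^\infty$, we have $u\in L^\infty(0,T;L^1+L^\infty)$. Let $\psi_R(x)=\psi_1(x/R)$, where $\psi_1\in C_c^\infty(\R^2;[0,1])$ equals $1$ near the origin.

Let $\theta$ be either $f$ or a passive scalar in $L^\infty(0,T;L^1\cap L^\infty)$. Let $B\subset\R$ be a Borel set at positive distance from $0$. Then $\mathbf 1_B(\theta)$ is bounded in $L^1\cap L^\infty$, so
$$\iint\mathbf 1_B(\theta)\,|u\cdot\nabla\psi_R|\,dx\,dt=O(1/R).$$
Letting $R\to\infty$ in \eqref{Chain} gives
\begin{equation}\label{Dist}
\big|\,|\{\theta(t)\in B\}|-|\{\theta(0)\in B\}|\,\big|\le A(t),\qquad 0\le t\le T .
\end{equation}
If $\theta(0)=0$, the choice $B=\{s:|s|>\varepsilon\}$ with $\varepsilon\to0$ yields
\begin{equation}\label{Zero}
|\{\theta(t)\ne0\}|\le A(t).
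\end{equation}

In the plane, \eqref{Sym} reads $\frac d{dt}\int\zeta\,d\omega=\iint H_\zeta\,d\omega\,d\omega$. For $\zeta=\psi_R$ the right side is $O(R^{-2})$. Hence
\begin{equation}\label{Mass}
\int f(t)\,dx+\sing(t)(\R^2)=\omega(0)(\R^2),\qquad 0\le t\le T.
\end{equation}

\subsection{Proof of Theorem \ref{ThmLag}}
Here $A\equiv0$. By \eqref{Zero}, applied to a difference of two solutions, the continuity equation has at most one solution in $L^\infty(0,T;L^1\cap L^\infty)$ for each datum.

We now use Ambrosio's theorem (\cite{A}; see \cite[Section 3]{AC}). It states that a divergence-free field in $L^\infty(0,T;L^1+L^\infty)$ with this uniqueness property has a unique regular Lagrangian flow $X$. Moreover $X(t,\cdot)$ preserves area, and every solution in the above class satisfies $\theta(t)\,dx=X(t,\cdot)_\#(\theta(0)\,dx)$.

By \eqref{Chain}, $\mathbf 1_B(f)$ is such a solution whenever $B$ is at positive distance from $0$. Thus $X(t,\cdot)$ maps almost every point of $\{f(0)\in B\}$ into $\{f(t)\in B\}$. These two sets have the same finite area and $X(t,\cdot)$ preserves area, so $\mathbf 1_B(f(X(t,x),t))=\mathbf 1_B(f(x,0))$ a.e. Letting $B$ run through the rational intervals at positive distance from $0$, we get $f(X(t,x),t)=f(x,0)$ a.e.

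In particular $\int f(t)$ and $\|f(t)\|_1$ are constant. By \eqref{Mass}, so is $\sing(t)(\R^2)$.

Both $\arctan f(t)$ and its square are weak-$*$ continuous in $t$, so $f(t)$ is continuous locally in measure. As its $L^1$ norm is constant, $f\in C([0,T];L^1)$.

If $\omega(t)=f(t)\,dx$ for a.e.\ $t$, then this holds for every $t$, because both sides are weak-$*$ continuous. \qed

\subsection{Proof of Theorem \ref{ThmDelort}}
The bound $A(t)\le C_*\Gamma t$ follows from \eqref{Mass}. The first two items are \eqref{Dist} and \eqref{Zero}.

For the third, let $d(\lambda)=|\{\omega(0)>\lambda\}|$, so that $F(a)=\int_0^\infty\min\{d(\lambda),a\}\,d\lambda$. By \eqref{Dist},
$$\int f(t)\,dx\ge\int_0^\infty\big(d(\lambda)-A(t)\big)_+\,d\lambda=\Gamma-F(A(t)).$$
Then \eqref{Mass} gives $\sing(t)(\R^2)\le F(A(t))$. It follows that $A'\le C_*F(A)$ a.e., with $A(0)=0$. If $\int_0^1da/F(a)=\infty$, Osgood's lemma forces $A\equiv0$, and hence $\sing\equiv0$. \qed

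\subsection{Proof of Corollary \ref{CorEnergy}}
Theorem \ref{ThmMain} is local, so a partition of unity gives \eqref{Chain} on $\T^2$ with $\psi=1$. Thus $f(t)$ and $\omega(0)$ are equimeasurable. Since $\omega(t)$ has total mass zero for every $t$, we get $\sing(t)(\T^2)=0$. As $\sing(t)\ge0$ for a.e.\ $t$, it vanishes for a.e.\ $t$.

Therefore $\omega\in L^\infty(0,T;L^{3/2})$. The field $u$ is weakly continuous in time and bounded in $W^{1,3/2}$, so $u\in C([0,T];L^2)$. By \cite[Theorem 1]{CLNS}, a weak solution on $\T^2$ with these two properties conserves energy. \qed

\end{document}
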